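\documentclass[12pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Sy}{\mathbb S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\sB}{\mathsf B}
\newcommand{\sA}{\mathsf A}
\newcommand{\dv}{\nabla\cdot}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\av}[1]{\langle #1\rangle}

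\title{\bf\Large Convergence rates in the stochastic homogenization of
plasticity equations, with and without hardening}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\begin{minipage}{14cm}
{\bf Abstract:} We prove an algebraic error estimate for the
homogenization of quasi-static small strain plasticity in dimension
$d\ge2$. The coefficients oscillate on a scale $\eps$ and are local
functions of independent random variables. We treat kinematic hardening
with an arbitrary convex flow potential, and also perfect plasticity. In
both models, stresses differ from their effective values by
$O(\eps^\alpha)$ in a weak norm, outside an event of exponentially small
probability. A two-scale approximation has an error $O(\eps^\alpha)$ in
mean square. The proof uses no estimates for cell problems: A coupling of
random media shows that solutions concentrate around their expectation,
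and this fact permits a direct comparison of the solutions on the scales
$\eps$ and $\eps/2$.
\end{minipage}
\end{center}

\section{Introduction}

A metal that was loaded beyond its yield limit remembers the loading, and
in a heterogeneous metal every grain keeps a record of its own.
Homogenization theory asserts that a sufficiently fine random mixture
nevertheless obeys a deterministic law. Whoever wants to use this law
must ask: How fine is sufficiently fine?

For elastic materials, the answer is well understood. For plastic
materials, the known homogenization theorems provide convergence, but no
bound on the error. This is true, in particular, for the theorem of Heida
and Schweizer \cite{HS}, which is our point of departure. We improve it
in two directions: We obtain a rate of convergence, and we cover
materials without hardening.

\subsubsection*{The plasticity system}

Let $Q\subset\R^d$, $d\ge2$, be a bounded Lipschitz domain and let
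$T>0$. The displacement $u^\eps$, the stress $\sigma^\eps$ and the
plastic strain $p^\eps$ satisfy, on $Q\times(0,T)$,
\begin{equation}\label{eq:system}
 -\dv\sigma^\eps=f,\qquad
 \nabla^su^\eps=C_\eps\sigma^\eps+p^\eps,\qquad
 \partial_tp^\eps\in\partial\Psi_\eps(\sigma^\eps-B_\eps p^\eps),
\end{equation}
with $u^\eps=U$ on $\partial Q$ and with zero initial values. Stresses
and strains take values in the space $\Sy$ of symmetric matrices. The
coefficients are rescaled stationary random fields,
$C_\eps(x)=C(x/\eps,\omega)$, and likewise for $B$ and $\Psi$. We
consider two cases, which are made precise in Assumption \ref{ass:data}.
\begin{itemize}
\item[(H)] {\em Hardening:} $B$ is positive definite, and $\Psi\ge0$ is
 convex with $\Psi(0)=0$.
\item[(P)] {\em Perfect plasticity:} $B=0$, and $\Psi$ is the indicator
 function of a random yield set, e.g.\ of von Mises or Tresca type.
\end{itemize}
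To treat them together, we use a state $X$, a tensor $A$, a potential
$\Phi$ and an output $V=MX$. With the back stress $b=Bp$, these are
\begin{equation}\label{eq:notation}
\begin{aligned}
 \text{(H):}\quad&X=(\sigma,b),\quad AX=(C\sigma,B^{-1}b),\quad
   \Phi(X)=\Psi(\sigma-b),\\
  &MX=(\sigma,\;B^{-1}b,\;C\sigma+B^{-1}b);\\
 \text{(P):}\quad&X=\sigma,\quad AX=C\sigma,\quad
   \Phi(X)=\Psi(\sigma),\quad MX=\sigma.
\end{aligned}
\end{equation}
Thus $V^\eps=(\sigma^\eps,p^\eps,\nabla^su^\eps)$ in case (H), and
$V^\eps=\sigma^\eps$ in case (P).

\subsubsection*{Known results and the approach via concentration}

With hardening, periodic homogenization was carried out in
\cite{AN,MT,SV,Vi}. For ergodic coefficients, Heida and Schweizer
\cite{HS} proved that $u^\eps$ converges weakly, almost surely, to the
solution of
\begin{equation}\label{eq:effective}
 -\dv\Sigma(\nabla^su)=f\ \text{ in }Q\times(0,T),\qquad
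 u=U\ \text{ on }\partial Q\times(0,T),
\end{equation}
where $\Sigma$ is a hysteresis operator. Later contributions concern
rate-independent systems with quadratic energies \cite{He},
rate-dependent monotone flow rules \cite{HN}, and spring networks
\cite{NV}. Without hardening, Francfort and Giacomini \cite{FG} derived a
two-scale evolution for periodic composites; see \cite{FG2} for a recent
analysis of the scalar static problem and \cite{Sab} for a duality method
in random media. All these results are qualitative. Haberland, Jaap,
Neukamm, Sander and Varga \cite{HJNSV} prove the convergence of
representative volume approximations for elastoplastic networks. They
point out that rates are known only in the elastic regime, and they study
the plastic regime numerically. We know of no earlier rate for
\eqref{eq:system} with $d\ge2$, even for periodic coefficients.

The quantitative theory of uniformly elliptic equations, linear
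\cite{NS,GO} or nonlinear \cite{AS,AM,FN}, does not cover
\eqref{eq:system}. In case (H), the strain-to-stress map is monotone with
respect to a pairing that contains a time derivative, and monotonicity
does not control this derivative. In case (P), strains are merely
measures, and a thin weak layer can change the stress in the whole body.

Our argument has two steps. Step 1 shows that $\sigma^\eps$ is close to
its own expectation in a weak norm. It makes no reference to the limit
problem. Step 2 shows that this property implies homogenization with a
rate: From the solutions on one scale we build almost admissible test
functions on another scale, and we obtain a Cauchy estimate along dyadic
scales.

Several tools are borrowed. The combination of concentration inequalities
with Meyers' estimate goes back to Naddaf and Spencer \cite{NS}, and the
coupling is due to Marton \cite{Ma}. In case (P) we use Widman's hole
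filling \cite{Wi}; related Caccioppoli estimates for static plasticity
appear in \cite{HK}. Step 2 uses a variant of unfolding \cite{CDG,MT,NV}
and a doubling of variables in the spirit of Kruzhkov \cite{Kr}.

\subsubsection*{The quantitative homogenization result}

Let $Y=[-\frac12,\frac12)^d$. Stationary fields are identified with
functions on $\hat\Omega=Y\times\Omega$, and $\av{\cdot}$ is the mean
over $\hat\Omega$; see Section \ref{sec:setting}, also for the spaces
$L^2_{sol}$ and $\mathcal V^2_{pot}$. We write $H^1_*(0,T;\cdot)$ for
$H^1$-functions that vanish at $t=0$. Functions on $Q$ are extended by
zero, with the exception of $U$, for which we fix an $H^2$-extension. For
states $Z$ in $\cH:=L^2(\R^d\times\hat\Omega)$ with stress component $z$
we set
\[
 (Z,\tilde Z)_A:=\int_{\R^d}\av{AZ\cdot\tilde Z},\qquad
 \Upsilon(Z):=\int_{\R^d}\av{\Phi(Z)},\qquad
 \ell(Z):=\int_{\R^d}\nabla^s\partial_tU:\av z .
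\]

\begin{defn}[The limit problem]\label{def:limit}
Let $q$ be the exponent of Assumption \ref{ass:data}. A field
$Z\in L^2(0,T;L^q(Q\times\hat\Omega))$ is {\em admissible} if
$\int_0^T\Upsilon(Z)<\infty$, if $z(t,x)\in L^2_{sol}$ for a.e.\ $(t,x)$,
and if $-\dv\av z=f$ in $Q\times(0,T)$. An admissible
$Z^0\in H^1_*(0,T;\cH)$ solves the {\em limit problem} if, for all
admissible $Z$,
\begin{equation}\label{eq:limit}
 \int_0^T\Big\{(\partial_tZ^0,Z^0-Z)_A+\Upsilon(Z^0)-\Upsilon(Z)
 -\ell(Z^0-Z)\Big\}\le0 .
\end{equation}
We set $V^0:=MZ^0$. The effective stress is $\av{z^0}$.
\end{defn}

\begin{rem}
In case (H), this is another form of \eqref{eq:effective}. We recall the
operators of \cite{HS}: Given $\xi\in H^1_*(0,T;\Sy)$, one solves the
cell problem
\begin{equation}\label{eq:cell}
 Cz+p=\xi+v^s,\quad \partial_tp\in\partial\Psi(z-Bp),\quad
 z(t)=z(t)^s\in L^2_{sol},\quad v(t)\in\mathcal V^2_{pot}
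\end{equation}
in $H^1_*(0,T;L^2(\hat\Omega))$ and sets $\Sigma(\xi)=\av z$ and
$\Pi(\xi)=\av p$.
\end{rem}

We use the weak norm $\|F\|_*:=\|1_QF\|_{H^{-1}(\R^d)}$, which is
equivalent to the dual norm of $H^1(Q)$. The homogenization error and the
two-scale error are
\begin{align*}
 \cE_\eps(\omega)&:=\sup_{t\le T}
   \big\|V^\eps(t,\cdot,\omega)-\av{V^0(t)}\big\|_*,\\
 \cR_\eps&:=\sup_{t\le T}\Big(\E\int_Q\Big|V^\eps(t,x,\omega)
 -\int_YV^0\big(t,x-\eps y',\tfrac x\eps,\omega\big)\,dy'\Big|^2dx
 \Big)^{1/2}.
\end{align*}

\begin{thm}[Homogenization in plasticity with a rate]\label{thm:main}
Let Assumption \ref{ass:data} hold, in case (H) or in case (P).

{\bf (i)} The limit problem has a unique solution, and
$\cR_\eps+\E\,\cE_\eps\to0$ as $\eps\to0$. In case (H), problem
\eqref{eq:effective} has a unique solution $u\in U+H^1_*(0,T;H^1_0(Q))$,
and
\[
 \av{V^0}=\big(\Sigma(\nabla^su),\Pi(\nabla^su),\nabla^su\big),\qquad
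 \sup_{t\le T}\|u^\eps(t)-u(t)\|_{L^2(Q)}\le c(Q)\,\cE_\eps .
\]

{\bf (ii)} Let also the independence Assumption \ref{ass:iid} hold. Then
there are $\alpha,\nu,m,c_0>0$ such that, for all $\eps\in(0,1]$ and
$s>0$,
\begin{equation}\label{eq:main}
 \cR_\eps+\E\,\cE_\eps\le c_0\,\eps^\alpha,\qquad
 \cP\big(\cE_\eps\ge c_0\,\eps^\alpha+s\big)
 \le\exp\big(-\eps^{-\nu}s^m/c_0\big).
\end{equation}
In case (H), $\nu=d$. The exponents depend only on $d,Q,\gamma,q$. The
constant $c_0$ depends in addition on $T$, $L$ and the norms of
$U,f,\sigma_f$.
\end{thm}

\begin{rem}
Part (ii) is the main point. The choice $s=\eps^{\nu/(2m)}$ gives an
algebraic error outside an event of probability
$\exp(-\eps^{-\nu/2}/c_0)$, hence an almost sure algebraic rate along
$\eps=1/n$. In case (H), no constant depends on $\Psi$; the estimate is
uniform, e.g., in the passage from viscoplasticity to rate-independent
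plasticity. For $f=0$ and $U=\xi(t)x$ we have $u=U$, so that
\eqref{eq:main} bounds $|Q|^{-1}\int_Q\sigma^\eps-\Sigma(\xi)$. This is a
rate for the averaging property of \cite{HS}, that is, for representative
volumes with affine boundary data.

The result has limitations. Our exponent $\alpha$ is small, and we do not
claim that it is optimal. In case (P) we control only stresses, since
displacements are in general not unique. For merely ergodic media, (i)
gives convergence in the mean, while \cite{HS} gives almost sure
convergence in case (H).
\end{rem}

\subsection{The stochastic setting}\label{sec:setting}

Let $(\Omega,\cP)$ be a complete probability space with separable
$L^2(\Omega)$, and let $(\tau_k)_{k\in\Z^d}$ be a measure preserving,
ergodic group action. A measurable field $F$ on $\R^d\times\Omega$ is
{\em stationary} if $F(y+k,\omega)=F(y,\tau_k\omega)$ for all $k\in\Z^d$.
It is determined by its restriction to $\hat\Omega$, and
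$\av F=\E\int_YF\,dy$. Translations in $y$ define an ergodic
$\R^d$-action on $\hat\Omega$, so that the following facts from
\cite[Chapter 7]{JKO} are available.

For $F\in L^2(\hat\Omega)$, almost surely,
$F(\cdot/\eps,\omega)\rightharpoonup\av F$ in $L^2_{loc}(\R^d)$. There is
an orthogonal decomposition
$L^2(\hat\Omega;\R^{d\times d})=\mathcal V^2_{pot}\oplus L^2_{sol}$ into
closed subspaces. Here $\mathcal V^2_{pot}$ consists of the fields of
mean zero whose realizations are gradients, and $L^2_{sol}$ consists of
the fields with $\nabla_y\cdot F=0$. We also use Korn's inequality
$\av{|v|^2}\le4\av{|v^s|^2}$ for $v\in\mathcal V^2_{pot}$, see
\cite[Section 2.3]{HS}.

Ergodicity alone yields no rate, even for linear laminates. We quantify
it as follows; examples are listed in Appendix \ref{sec:examples}.

\begin{assumption}[Independence]\label{ass:iid}
We have $\Omega=\Omega_0^{\Z^d}$ for a standard Borel space $\Omega_0$,
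the measure $\cP$ is the (completed) product of copies of a probability
measure $\cP_0$, and $(\tau_k\omega)_i=\omega_{i+k}$. For some $L\ge0$,
the coefficients at points $y\in Y$ depend only on
$(\omega_i)_{|i|\le L}$.
\end{assumption}

\subsection{Solution concept and existence result}

We denote by $s_D$ the trace-free part of $s\in\Sy$ and by $I$ the unit
matrix.

\begin{assumption}[Coefficients and data]\label{ass:data}
The coefficients are jointly measurable and stationary, and
$\gamma\in(0,1)$. Each $C(y,\omega)$ is a symmetric operator on $\Sy$
with spectrum in $[\gamma,1/\gamma]$. Each
$\Psi(\cdot\,;y,\omega):\Sy\to[0,\infty]$ is convex and lower
semicontinuous and vanishes at $0$. The data satisfy
$U\in H^1_*(0,T;H^2(Q;\R^d))$ and $f\in H^1_*(0,T;L^q(Q;\R^d))$. One of
the following holds.
\begin{itemize}
\item[(H)] We have $q=2$, and $B(y,\omega)$ is symmetric with spectrum in
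 $[\gamma,1/\gamma]$.
\item[(P)] We have $d<q<\infty$ and $B=0$, and $\Psi$ is the indicator
 function of a set $K(y,\omega)$ with $K+\R I=K$ and $|s_D|\le1/\gamma$
 for all $s\in K$. The load is safe: There is
 $\sigma_f\in H^1_*(0,T;L^\infty(Q;\Sy))$ with $-\dv\sigma_f=f$ and
 \begin{equation}\label{eq:safe}
  \sigma_f(t,x)+s\in K(y,\omega)\quad
  \text{for all $|s|\le\gamma$, all $t,y,\omega$, and a.e.\ $x$.}
 \end{equation}
\end{itemize}
\end{assumption}

No continuity in $y$ is required. For $f=0$ we can take $\sigma_f=0$ as
soon as all yield sets contain the ball of radius $\gamma$ around $0$. We
write $a\lesssim b$ if $a\le cb$ with a constant $c$ that has the same
dependencies as $c_0$. Open balls of radius $r$ are denoted by $\sB_r$.

\begin{defn}[Stress formulation of the $\eps$-problem]\label{def:eps}
For fixed $\omega$, a state $X^\eps\in H^1_*(0,T;L^2(Q))$ solves the
$\eps$-problem if, for a.e.\ $t$, we have $-\dv\sigma^\eps=f$,
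$\int_Q\Phi_\eps(X^\eps)<\infty$, and
\begin{equation}\label{eq:VI}
\begin{split}
 J_\eps(t;\tilde X):=\int_Q\Big\{&A_\eps\partial_tX^\eps\cdot(X^\eps-\tilde X)
 +\Phi_\eps(X^\eps)-\Phi_\eps(\tilde X)\\
 &-\nabla^s\partial_tU:(\sigma^\eps-\tilde\sigma)\Big\}\le0
\end{split}
\end{equation}
for all $\tilde X\in L^2(Q)$ whose stress component satisfies
$-\dv\tilde\sigma=f(t)$.
\end{defn}

In case (P), this is the classical formulation of the Prandtl--Reuss
model in terms of stresses \cite{DL}.

\begin{thm}[Existence and uniform estimates]\label{thm:exist}
Under Assumption \ref{ass:data}, the $\eps$-problem has a unique
solution, and the solution is measurable in $\omega$. There is an
exponent $\bar q>2$, $\bar q\ge q$, such that, for all $\eps$ and
$\omega$,
\begin{equation}\label{eq:apriori}
 \|X^\eps\|_{H^1(0,T;L^2(Q))}+\sup_t\|X^\eps(t)\|_{L^{\bar q}(Q)}
 +\int_0^T\!\!\int_Q\Phi_\eps(X^\eps)\lesssim1 .
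\end{equation}
In case (H), the $\eps$-problem is equivalent to \eqref{eq:system} with
$u^\eps\in U+H^1_*(0,T;H^1_0(Q))$, and
\begin{equation}\label{eq:meyers}
 \int_Q\Big(\int_0^T|\partial_tX^\eps|^2\,dt\Big)^{\bar q/2}dx\lesssim1 .
\end{equation}
\end{thm}

From now on we abbreviate $\theta:=\frac12-\frac1{\bar q}>0$.

\paragraph{Plan of the proof.}
Section \ref{sec:conc} deals with a fixed $\eps$. It contains the proof
of Theorem \ref{thm:exist} and ends with Step 1, the concentration result
of Theorem \ref{thm:conc}. In Section \ref{sec:proof} we construct test
functions and use them twice: to identify the limit, and to carry out
Step 2 in Theorem \ref{thm:cauchy}.

\section{The $\eps$-problem and concentration of solutions}
\label{sec:conc}

In this section we omit the superscript $\eps$ on solutions within
proofs, and a dot denotes a time derivative.

\subsection{Symmetric fields with prescribed divergence}

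For $g\in L^q(Q;\R^d)$, let $[g]$ be the infimum of $\|\zeta\|$ over all
$\zeta:Q\to\Sy$ with $\dv\zeta=g$ in $Q$. The norm is that of $L^2(Q)$ in
case (H) and that of $L^\infty(Q)$ in case (P). Clearly, $[\,\cdot\,]$ is
subadditive.

\begin{lem}\label{lem:div}
{\rm(a)} The divergence has a bounded linear right inverse
$\mathcal T:L^2(Q;\R^d)\to H^1(Q;\Sy)$.

{\rm(b)} There is $\kappa\in(0,1]$ with
$[g]\lesssim\|g\|_{L^q(Q)}^{1-\kappa}\|g\|_{H^{-1}(Q)}^{\kappa}$.

{\rm(c)} Let $s\in L^2(Q;\Sy)$ satisfy $\dv s=0$ and $s_D\in L^\infty$,
and let $2\le a<\infty$. For every ball $\sB_r$ with center in $Q$ there
is $\pi\in\R$ with
$\|s-\pi I\|_{L^a(Q\cap\sB_r)}\le c(a,Q)\,r^{d/a}\|s_D\|_{L^\infty}$.
\end{lem}

\begin{proof}
(a) Let $\Gamma$ be the symmetric gradient of Kelvin's fundamental
solution of $\dv\nabla^s$. It is smooth away from $0$ and homogeneous of
degree $1-d$. We set $\mathcal Tg=\Gamma*g$. The gradient of
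$\mathcal Tg$ is obtained from $g$ by a bounded Fourier multiplier.

(b) In case (H) we solve $\dv\nabla^sw=g$ in $H^1_0(Q)$, take
$\zeta=\nabla^sw$, and obtain $\kappa=1$. In case (P) we take
$\zeta=\Gamma*g$. For $x\in Q$ and $0<l\le1$, let $\eta$ be a cut-off
function with $|\nabla\eta|\lesssim1/l$ that vanishes within distance $l$
of $\partial Q\cup\{x\}$ and equals $1$ beyond distance $2l$. Then
$\|\eta\,\Gamma(x-\cdot)\|_{H^1_0(Q)}\lesssim l^{-d}$. The set
$Q\cap\{\eta\ne1\}$ has measure $\lesssim l$, the kernel is bounded in
$L^a(Q)$ for every $a<d/(d-1)$, and the dual exponent of $q$ satisfies
$q'<d/(d-1)$. By H\"older's inequality,
$\|(1-\eta)\Gamma(x-\cdot)\|_{L^{q'}(Q)}\lesssim l^{e}$ for some
$e=e(d,q)>0$. Therefore
\[
 |\zeta(x)|\lesssim l^e\|g\|_{L^q}+l^{-d}\|g\|_{H^{-1}} .
\]
We choose $l^{e+d}$ proportional to $\|g\|_{H^{-1}}/\|g\|_{L^q}$ and
obtain $\kappa=e/(e+d)$.

(c) Since $Q$ is Lipschitz, for small $r$ there is a domain $O$ with
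$Q\cap\sB_r\subset O\subset Q$, of diameter $\lesssim r$, that is
star-shaped with respect to a ball of radius $\gtrsim r$. For the
remaining $r$ we take $O=Q$. For $\varphi\in L^2(O)$ of mean zero,
Bogovskii's operator \cite[Section III.3]{Ga} provides $w\in H^1_0(O)$
with $\dv w=\varphi$ and
$\|\nabla w\|_{L^{a'}}\le c(a,Q)\|\varphi\|_{L^{a'}}$. Writing
$s=s_D+\tilde\pi I$, we have
$\int_O\tilde\pi\varphi=-\int_Os_D:\nabla w$. By duality, the claim holds
with $\pi$ the mean of $\tilde\pi$ over $O$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:exist}}

\paragraph{Existence in case (H).}
We set $\sigma_f:=-\mathcal Tf\in H^1_*(0,T;H^1(Q))$ and consider the
Hilbert space $\{(s,b)\in L^2(Q)\,|\,\dv s=0\}$ with the scalar product
induced by $A_\eps$. For $y=X-(\sigma_f,\sigma_f)$, inequality
\eqref{eq:VI} reads $\dot y+\partial\varphi(y)\ni F$, $y(0)=0$. Here
$\varphi=\int_Q\Phi_\eps\ge0=\varphi(0)$ is convex and lower
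semicontinuous, and $F$ is the orthogonal projection of
$A_\eps^{-1}(\nabla^s\dot U,0)-(\dot\sigma_f,\dot\sigma_f)$. Such an
inclusion has a unique $H^1$-solution, and
$\|\dot y\|_{L^2(0,T)}\le\|F\|_{L^2(0,T)}$, see
\cite[Th\'eor\`eme 3.6]{Br}. The test function
$\tilde X=(\sigma_f,\sigma_f)$ gives the bound for $\Phi_\eps(X)$.

Let $p=B_\eps^{-1}b$. The test functions $X\pm(s,s)$ with $\dv s=0$ show
that $C_\eps\sigma+p-\nabla^sU$ is orthogonal to all symmetric solenoidal
fields. By Korn's inequality, it equals $\nabla^s(u-U)$ with
$u-U\in H^1_*(0,T;H^1_0(Q))$. The test functions $(\sigma,\tilde b)$ give
the flow rule. Conversely, for a solution of \eqref{eq:system}, an
integration by parts turns \eqref{eq:VI} into the integrated subgradient
inequality for $\Psi_\eps$.

\paragraph{Higher integrability in case (H).}
We follow the usual proof of Meyers' estimate, for functions of $x$ with
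values in $L^2(0,T)$. The norm of this space is denoted by $|\cdot|_T$.
For a.e.\ $x$, the chain rule \cite[Lemme 3.3]{Br} gives
$\int_0^T\dot p:(\dot\sigma-\dot b)=\Psi_\eps(\sigma(T)-b(T))\ge0$. Hence
\[
 \int_0^T\dot\sigma:\nabla^s\dot u\,dt
 \ge\gamma\big(|\dot\sigma|_T^2+|\dot p|_T^2\big)
 \gtrsim|\nabla^s\dot u|_T^2 ,
\]
and consequently $|\dot X|_T\lesssim|\nabla^s\dot u|_T$. We set
$w=\dot u-\dot U$, $\mathsf g=|\nabla w|_T$ and
$\mathsf f=|\nabla\dot U|_T+|\dot\sigma_f|_T$ in $Q$, all extended by
zero. Then $\|\mathsf g\|_{L^2}\lesssim1$. The inequalities of Minkowski
and Sobolev give $\|\mathsf f\|_{L^{2d/(d-1)}}\lesssim1$.

We consider concentric balls with an arbitrary center in $\R^d$ and a
small radius $r$. If $\sB_{2r}\subset Q$, let $O=\sB_{2r}$; otherwise let
$O=\sB_{4r}\setminus Q$. In both cases $|O|\gtrsim r^d$. Let $\bar w(t)$
be the mean of $w(t)$ over $O$, which is zero in the second case. With a
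cut-off function $\eta$ between $\sB_r$ and $\sB_{2r}$, we test
$\dv(\dot\sigma-\dot\sigma_f)=0$ with $\eta^2(w-\bar w)$ and integrate in
time. The above pointwise bounds, Young's inequality, and Korn's
inequality for $\eta(w-\bar w)$ yield
\[
 \int_{\sB_r}\mathsf g^2\lesssim
 r^{-2}\int_{\sB_{2r}}|w-\bar w|_T^2+\int_{\sB_{2r}}\mathsf f^2 .
\]
By \cite[Lemma 7.16]{GT} and Minkowski's inequality,
$|w(x)-\bar w|_T\lesssim\int_{\sB_{4r}}|x-x'|^{1-d}\mathsf g(x')\,dx'$.
With $a=2d/(d+1)<2$, Young's convolution inequality now gives
\[
 r^{-d}\int_{\sB_r}\mathsf g^2\lesssim
 \Big(r^{-d}\int_{\sB_{4r}}\mathsf g^a\Big)^{2/a}
 +r^{-d}\int_{\sB_{4r}}\mathsf f^2 ,
\]
with a constant that depends only on $d,Q,\gamma$. By Gehring's lemma
\cite[Chapter V, Proposition 1.1]{Gi}, such a reverse H\"older inequality
implies
$\|\mathsf g\|_{L^{\bar q}}\lesssim\|\mathsf g\|_{L^2}+\|\mathsf f\|_{L^{\bar q}}$
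for some $\bar q\in(2,2d/(d-1)]$. This proves \eqref{eq:meyers}, and
\eqref{eq:apriori} follows because $X(0)=0$.

\paragraph{Case (P).}
Let $\cK$ be the set of all $s\in L^2(Q;\Sy)$ with $s(x)\in K_\eps(x)$
a.e., and let $\cK(t)=\{s\in\cK\,|\,-\dv s=f(t)\}$. For $s\in\cK(t_1)$,
Lemma \ref{lem:div} (c) provides $\pi\in\R$ with
\begin{equation}\label{eq:pressure}
 \|s-\sigma_f(t_1)-\pi I\|_{L^q(Q)}\lesssim1 .
\end{equation}
Let $\Delta=\|\sigma_f(t_2)-\sigma_f(t_1)\|_{L^\infty}$ and
$\lambda=\gamma/(\gamma+\Delta)$. By convexity and \eqref{eq:safe},
\[
 s':=\sigma_f(t_2)+\lambda\big(s-\sigma_f(t_1)\big)+(1-\lambda)\pi I
 \in\cK(t_2),
\]
and \eqref{eq:pressure} gives $\|s'-s\|_{L^2}\lesssim\Delta$. The closed
convex sets $\cK(t)-C_\eps^{-1}\nabla^sU(t)$ therefore move, in the
Hausdorff distance, with a speed that is bounded in $L^2(0,T)$.

In the scalar product induced by $C_\eps$, inequality \eqref{eq:VI} is
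the sweeping process for $\sigma-C_\eps^{-1}\nabla^sU$ with these sets.
By Moreau's theorem \cite{Mo}, it has a unique absolutely continuous
solution, whose speed is at most that of the sets. This gives the
$H^1$-bound. Together with \eqref{eq:pressure} for $s=\sigma(t_1)$, it
gives $|\pi|\lesssim1$, and \eqref{eq:apriori} follows with $\bar q=q$.

\paragraph{Measurability.}
In both cases the solution is the limit of the implicit Euler scheme.
Each step of the scheme is the unique minimizer of a functional that is
jointly measurable in the state and in $\omega$. It is therefore
measurable in $\omega$.\qed

\subsection{Test functions that violate the constraints}

Without hardening, the plastic strain rate may be a singular measure, and
\eqref{eq:meyers} is not available. The next lemma is a substitute. It
expresses that no single cell $Q_k:=Q\cap\eps(k+Y)$ carries a noticeable
part of the dissipation. Here $d\ge2$ is essential.

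\begin{lem}[Violation of the yield condition]\label{lem:penalty}
In case (P), let $t$ be such that \eqref{eq:VI} holds, and set
$G=\nabla^s\partial_tU(t)-C_\eps\partial_t\sigma^\eps(t)$. Let
$\tilde\sigma\in L^2(Q;\Sy)$ satisfy $-\dv\tilde\sigma=f(t)$ and
$\dist(\tilde\sigma,K_\eps)\le c_k<\infty$ a.e.\ in $Q_k$, for all $k$.
Then, with some $\nu=\nu(d,Q,\gamma)\in(0,d]$,
\[
 \int_QG:(\tilde\sigma-\sigma^\eps(t))\lesssim\|G\|_{L^2(Q)}
 \min\Big\{\max_kc_k,\ \eps^{\nu/2}\Big(\sum_kc_k^2\Big)^{1/2}\Big\}.
\]
\end{lem}

\begin{proof}
{\em Step 1: A Lagrange multiplier.} Let $\mathcal S$ be the space of all
$s\in L^2(Q;\Sy)$ with $\dv s=0$ and $s_D\in L^\infty$. For trace-free
$\phi\in L^\infty(Q;\Sy)$ we define
\[
 j(\phi):=\sup\Big\{\int_QG:s\ \Big|\ s\in\mathcal S,\
 \sigma+s-\phi\in\cK\Big\}.
\]
The function $j$ is concave, and \eqref{eq:VI} states that $j(0)=0$. The
choice $s=\sigma_f-\sigma$ shows that $j$ is bounded from below on
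$\{\|\phi\|_{L^\infty}\le\gamma\}$. Hence $j$ never takes the value
$+\infty$, is continuous at $0$, and has a supergradient
$\mu\in(L^\infty)^*$ there. We write $\mu(s):=\mu(s_D)$ whenever $s_D$ is
bounded. For $s\in\mathcal S$ and $\hat\sigma\in\cK$, the choice
$\phi=(\sigma+s-\hat\sigma)_D$ gives
$\int_QG:s\le\mu(\sigma+s-\hat\sigma)$. It follows that
\begin{equation}\label{eq:mu}
 \mu(s)=\int_QG:s\quad\forall s\in\mathcal S,\qquad
 \mu(\hat\sigma-\sigma)\le0\quad\forall\hat\sigma\in\cK .
\end{equation}
The variation
$|\mu|(O):=\sup\{\mu(1_O\phi)\,|\,\|\phi\|_{L^\infty(Q)}\le1\}$ is
finitely additive and vanishes on null sets. We insert in \eqref{eq:mu}
the field $\hat\sigma$ that equals $\sigma_f+\gamma\phi$ on $O$ and
$\sigma$ elsewhere, and find
\begin{equation}\label{eq:var}
 \gamma|\mu|(O)\le\mu\big(1_O(\sigma-\sigma_f)\big).
\end{equation}
Since $\sigma-\sigma_f\in\mathcal S$, this implies
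$|\mu|(Q)\lesssim\|G\|_{L^2}$.

\smallskip
{\em Step 2: Localization of the stress.} We consider concentric balls
with center in $Q$ and small radius $r$, and the annulus
$\sA=\sB_{8r}\setminus\overline{\sB_r}$. Let
$\eta\in C_c^\infty(\sB_{2r};[0,1])$ equal $1$ on $\sB_r$, with
$|\nabla\eta|\lesssim1/r$. By Lemma \ref{lem:div} (c), there is $\pi$
such that $s_0=\sigma-\sigma_f-\pi I$ satisfies
$\|s_0\|_{L^d(Q\cap\sB_{2r})}\lesssim r$. The function
$g=1_Qs_0\nabla\eta$ vanishes outside $\sA$, and $\|g\|_{L^d}\lesssim1$.
We claim that
\begin{equation}\label{eq:HB}
 \Big|\int_Qg\cdot\varphi\Big|\lesssim\|\nabla^s\varphi\|_{L^1(\sA)}
 \qquad\forall\varphi\in C_c^\infty(Q;\R^d).
\end{equation}
The annulus is connected. The Sobolev--Korn inequality
\cite[Chapter II]{Te} therefore provides an infinitesimal rigid motion
$\varphi_0$ with
$\|\varphi-\varphi_0\|_{L^{d/(d-1)}(\sA)}\lesssim\|\nabla^s\varphi\|_{L^1(\sA)}$,
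and by scaling the constant does not depend on $r$.

If $\sB_{2r}\subset Q$, then
$\int g\cdot\varphi_0=\int s_0:\nabla^s(\eta\varphi_0)=0$, and
\eqref{eq:HB} follows from H\"older's inequality. Otherwise $\sB_{2r}$
contains a point of $\partial Q$. By the exterior cone property,
$\sA\setminus Q$ then contains a ball of radius $\gtrsim r$. On this ball
$\varphi$ vanishes. Since $\varphi_0$ is affine, its
$L^{d/(d-1)}$-norm on $\sA$ is controlled by its norm on the ball, hence
by $\|\nabla^s\varphi\|_{L^1(\sA)}$. Again \eqref{eq:HB} follows.

By \eqref{eq:HB} and the Hahn--Banach theorem, there is a symmetric field
$\zeta$ that vanishes outside $\sA$, with
$\|\zeta\|_{L^\infty}\lesssim1$ and $-\dv\zeta=g$ in $Q$. Then
$s:=\eta s_0+\zeta$ belongs to $\mathcal S$ and vanishes outside
$\sB_{8r}$. It satisfies $s_D=(\sigma-\sigma_f)_D$ on $\sB_r$,
$\|s_D\|_{L^\infty}\lesssim1$ and $\|s\|_{L^2}\lesssim r^{d/2}$. All
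constants in this step depend only on $d,Q,\gamma$.

\smallskip
{\em Step 3: Hole filling.} By \eqref{eq:var} and \eqref{eq:mu},
\[
 \gamma|\mu|(\sB_r)\le\int_QG:s-\mu(1_{\sA}s)
 \le c\Big(r^{d/2}\|G\|_{L^2}+|\mu|(\sB_{8r})-|\mu|(\sB_r)\Big).
\]
Thus
$|\mu|(\sB_r)\le\frac c{c+\gamma}|\mu|(\sB_{8r})+r^{d/2}\|G\|_{L^2}$.
Iteration gives $|\mu|(\sB_r)\lesssim r^\nu\|G\|_{L^2}$ for some
$\nu\in(0,d/2)$. In particular,
\[
 \sum_k|\mu|(Q_k)\lesssim\|G\|_{L^2},\qquad
 \sum_k|\mu|(Q_k)^2\lesssim\eps^\nu\|G\|_{L^2}^2 .
\]
Let $\hat\sigma\in\cK$ be the pointwise projection of $\tilde\sigma$ onto
$K_\eps$. Since $\tilde\sigma-\sigma\in\mathcal S$, \eqref{eq:mu} yields
\[
 \int_QG:(\tilde\sigma-\sigma)=\mu(\tilde\sigma-\sigma)
 \le\mu(\tilde\sigma-\hat\sigma)\le\sum_kc_k|\mu|(Q_k).
\]
Both asserted bounds follow.
\end{proof}

\begin{lem}[Violation of the balance of forces]\label{lem:defect}
In both cases, for a.e.\ $t$ and all $\tilde X\in L^2(Q)$ with
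$\int_Q\Phi_\eps(\tilde X)<\infty$ and $\dv\tilde\sigma\in L^q(Q)$,
\[
 J_\eps(t;\tilde X)\lesssim
 \big(\|\partial_tX^\eps(t)\|_{L^2}+\|\nabla\partial_tU(t)\|_{L^2}\big)\,
 [\dv\tilde\sigma+f(t)] .
\]
\end{lem}

\begin{proof}
Let $\dv\zeta=\dv\tilde\sigma+f(t)$. In case (H), the state
$\tilde X-(\zeta,\zeta)$ is allowed in \eqref{eq:VI}, and it has the same
value of $\Phi_\eps$ as $\tilde X$. The other terms of $J_\eps$ are
affine in $\tilde X$. In case (P), we write
$J_\eps(t;\tilde\sigma)=\int_QG:(\tilde\sigma-\zeta-\sigma)+\int_QG:\zeta$
and use Lemma \ref{lem:penalty} with $c_k=\|\zeta\|_{L^\infty}$.
\end{proof}

\subsection{The concentration property}

We need Marton's coupling \cite{Ma} in its two-sided form and include the
short proof.

\begin{lem}[Marton's coupling]\label{lem:marton}
Let $\cP=\cP_0^{\otimes N}$ and let $\mathcal A$ be an event with
$\cP(\mathcal A)=e^{-\Lambda}>0$. There is a random pair
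$(\omega,\omega')$ with marginals $\cP$ and $\cP(\cdot\,|\mathcal A)$
such that $a_i:=\mathbb P(\omega_i\ne\omega_i'\,|\,\omega)$ and
$a_i':=\mathbb P(\omega_i\ne\omega_i'\,|\,\omega')$ satisfy
$\E\sum_i\big(a_i^2+(a_i')^2\big)\le2\Lambda$.
\end{lem}

\begin{proof}
We draw $\omega'$ from $\cP(\cdot\,|\mathcal A)$. Let $\varphi_i$ be the
conditional $\cP_0$-density of $\omega_i'$, given $(\omega'_j)_{j<i}$.
Given $\omega'$, and independently for each $i$, we set
$\omega_i=\omega_i'$ with probability
$\min\{1,1/\varphi_i(\omega_i')\}$. In the complementary event $E_i$, we
draw $\omega_i$ from the normalized measure $(1-\varphi_i)_+\cP_0$. Then
$a_i'\le(1-1/\varphi_i(\omega'_i))_+$.

Let $\mathcal G_i$ be generated by $(\omega_j,\omega_j',E_j)_{j\le i}$.
Since $\int(\varphi_i-1)_+\,d\cP_0=\int(1-\varphi_i)_+\,d\cP_0$, the
conditional density of $\omega_i$ given $\mathcal G_{i-1}$ is
$\min\{1,\varphi_i\}+(1-\varphi_i)_+=1$. Hence $\omega$ has law $\cP$,
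and $(\omega_j)_{j>i}$ is independent of $\mathcal G_i$. It follows that
$\mathbb P(E_i\,|\,\mathcal G_{i-1},\omega)=(1-\varphi_i(\omega_i))_+$.
By Jensen's inequality and Taylor's formula,
\[
 \E\big(a_i^2+(a_i')^2\big)
 \le\E\int\frac{(\varphi_i-1)^2}{\max\{1,\varphi_i\}}\,d\cP_0
 \le2\,\E\int(\varphi_i\log\varphi_i-\varphi_i+1)\,d\cP_0 .
\]
The right-hand side equals $2\,\E\log\varphi_i(\omega_i')$. We sum over
$i$ and use $\prod_i\varphi_i(\omega_i')=e^\Lambda$.
\end{proof}

\begin{thm}[Concentration]\label{thm:conc}
Let Assumptions \ref{ass:iid} and \ref{ass:data} hold and let $\eps\le1$.
Set $m=8/\theta$. Let $\nu=d$ in case (H), and let $\nu$ be as in Lemma
\ref{lem:penalty} in case (P). Every $1$-Lipschitz function
$F:C([0,T];L^2(Q))\to\R$ satisfies
\begin{equation}\label{eq:conc}
 \cP\big(F(V^\eps)\ge\E F(V^\eps)+s\big)\le\exp(-\eps^{-\nu}s^m/c)
 \qquad\forall s>0,
\end{equation}
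with a constant $c\lesssim1$. Moreover, there is $\beta\in(0,1]$ with
\begin{equation}\label{eq:fluct}
 \sup_{t\le T}\E\,\|V^\eps(t)-\E V^\eps(t)\|_*^2\lesssim\eps^{2\beta}.
\end{equation}
\end{thm}

\begin{proof}
The solution depends on $N\lesssim\eps^{-d}$ coordinates of $\omega$. Let
$\mathcal A$ be the event in \eqref{eq:conc}; we may assume
$\cP(\mathcal A)=e^{-\Lambda}>0$. We use the coupling of Lemma
\ref{lem:marton} and mark all quantities that belong to $\omega'$ with a
prime. Since $s\le\E(F(V')-F(V))$, estimate \eqref{eq:conc} follows from
\begin{equation}\label{eq:transport}
 \E\sup_t\|V(t)-V'(t)\|_{L^2}\lesssim(\eps^\nu\Lambda)^{\theta/8}.
\end{equation}
By \eqref{eq:apriori}, it suffices to show this for
$\eps^\nu\Lambda\le1$. Let $D$ be the union of the cells $Q_k$ for which
$\omega_i\ne\omega_i'$ for some $i$ with $|i-k|\le L$. The two media
coincide on $Q\setminus D$, and
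\begin{equation}\label{eq:D}
 \E|D|\lesssim\eps^d\,\E\sum_ia_i\le\eps^d(2N\Lambda)^{1/2}
 \lesssim(\eps^d\Lambda)^{1/2}.
\end{equation}

\smallskip
{\em Step 1: Case (H).} The two solutions have the same data, hence
\[
 \int_0^t\!\!\int_Q(\sigma-\sigma'):\nabla^s(\dot u-\dot u')=0 .
\]
On $Q\setminus D$, by monotonicity of $\partial\Psi_\eps$, the integrand
is at least $\frac12\partial_t\big(A_\eps(X-X')\cdot(X-X')\big)$. On $D$,
both the time integral of its modulus and $\sup_t|V-V'|^2$ are bounded by
a multiple of $|\dot X|_T^2+|\dot X'|_T^2$. With \eqref{eq:meyers} we
obtain
\[
 \sup_t\|V(t)-V'(t)\|_{L^2}^2\lesssim
 \int_D\big(|\dot X|_T^2+|\dot X'|_T^2\big)\lesssim|D|^{2\theta}.
\]
Jensen's inequality and \eqref{eq:D} give \eqref{eq:transport}.

\smallskip
{\em Step 2: Case (P).} The field
$\tilde\sigma(t)=\E(\sigma'(t)\,|\,\omega)$ satisfies
$-\dv\tilde\sigma=f$. We have $\dist(\sigma',K_\eps)\le\gamma^{-1}1_D$,
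and the distance to $K_\eps$ is a convex function. Lemma
\ref{lem:penalty} therefore applies, in the medium $\omega$, with
$c_k=\gamma^{-1}\sum_{|i-k|\le L}a_i$. We find
\[
 \E\int_0^t\!\!\int_QG:(\sigma'-\sigma)
 =\E\int_0^t\!\!\int_QG:(\tilde\sigma-\sigma)
 \lesssim\eps^{\nu/2}\,\E\Big(\sum_ia_i^2\Big)^{1/2}
 \lesssim(\eps^\nu\Lambda)^{1/2}.
\]
Conditioning on $\omega'$ gives the same bound for $G':(\sigma-\sigma')$.
The sum of the two integrands is
\[
 \tfrac12\partial_t\big(C_\eps(\sigma-\sigma'):(\sigma-\sigma')\big)
 +1_D\,(C_\eps-C'_\eps)\dot\sigma':(\sigma-\sigma').
\]
By \eqref{eq:apriori} and H\"older's inequality, the integral of the last
term is $O(|D|^\theta)$. Hence
$\E\|\sigma(t)-\sigma'(t)\|_{L^2}^2\lesssim(\eps^\nu\Lambda)^{\theta/2}$
for every $t$. For functions $w\in H^1_*(0,T)$ with values in a Hilbert
space,
\begin{equation}\label{eq:sup}
 \sup_t\|w(t)\|^2\le2\,\|w\|_{L^2(0,T)}\|\dot w\|_{L^2(0,T)} .
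\end{equation}
With $w=\sigma-\sigma'$, this gives \eqref{eq:transport}.

\smallskip
{\em Step 3: The weak norm.} Let $(e_k)_{k\in\Z^d}$ be the real Fourier
basis of a large cube that contains $\overline Q$. We apply
\eqref{eq:conc} to the components of $\pm\int_QV(t)e_k$ and find that
their variances are $O(\eps^{2\nu/m})$. We use this for $|k|\le n$, and
\eqref{eq:apriori} for the other modes:
\[
 \E\|V(t)-\E V(t)\|_*^2\lesssim
 \sum_k\frac{\operatorname{Var}\int_QV(t)e_k}{1+|k|^2}
 \lesssim n^d\eps^{2\nu/m}+n^{-2}.
\]
The choice $n=\eps^{-\beta}$ with $\beta=\nu/(m(d+2))$ proves
\eqref{eq:fluct}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Preliminaries on unfolding}

In order to compare solutions on different scales, we map them into the
common space $\cH$. For $X$ on $\R^d\times\Omega$ and $Z$ on
$\R^d\times\hat\Omega$ we define
\begin{align*}
 \cU_\eps X(x,y,\omega)&:=X\big(\eps(y+k),\tau_{-k}\omega\big),
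 \quad\text{where }k\in\Z^d,\ \eps(y+k)\in x+\eps Y,\\
 \cF_\eps Z(x,\omega)&:=\int_YZ\big(x-\eps y',\tfrac x\eps,\omega\big)\,dy' .
\end{align*}
The field $\cU_\eps X$ is stationary in $(y,\omega)$. We set
$\chi_\eps=\eps^{-d}1_{\eps Y}$. Convolutions always act on the variable
$x$.

\begin{lem}\label{lem:unfold}
{\rm(a)} Both operators preserve integrals. In every $L^a$, $\cU_\eps$ is
an isometry and $\cF_\eps$ is a contraction. They are adjoint to each
other, and $\cF_\eps\cU_\eps=\mathrm{id}$. Furthermore,
$\cU_\eps(\Phi_\eps(X))=\Phi(\cU_\eps X)$, and the same rule holds for
$A$ and $M$.

{\rm(b)} We have $\av{\cU_\eps X}=\chi_\eps*\E X$. For
$\varphi\in H^1(\R^d)$, we have $\cF_\eps\varphi=\chi_\eps*\varphi$ and
$\|\cU_\eps\varphi-\varphi\|_{\cH}\lesssim\eps\|\nabla\varphi\|_{L^2}$.

{\rm(c)} For $\psi\in C_c^\infty(\R^d)$ and $\psi'=\psi*\chi_\eps$,
\begin{equation}\label{eq:sum}
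 (\psi*\cU_\eps X)(x,y,\omega)=\eps^d\sum_{k\in\Z^d}
 \psi'\big(x-\eps(y+k)\big)\,X\big(\eps(y+k),\tau_{-k}\omega\big).
\end{equation}
At all points $x$ with $x-\supp\psi'\subset Q$,
\begin{equation}\label{eq:divy}
 \nabla_y\cdot(\psi*\cU_\eps\sigma^\eps)
 =-\eps\,\nabla_x\cdot(\psi*\cU_\eps\sigma^\eps)-\eps\,\psi*\cU_\eps f .
\end{equation}

{\rm(d)} If $Z\in\cH$ and $\av Z=0$, then $\E\|\cF_\eps Z\|_*^2\to0$ as
$\eps\to0$.
\end{lem}

\begin{proof}
(a) We substitute $x=\eps(y+k)$ and use stationarity:
\[
 \E\int_{\R^d}\cF_\eps Z=\eps^d\sum_k\int_Y\int_Y
 \E\,Z\big(\eps(y+k-y'),y,\omega\big)\,dy'\,dy=\int_{\R^d}\av Z .
\]
For $y'\in Y$ we have
$\cU_\eps X(x-\eps y',x/\eps,\omega)=X(x,\omega)$, hence
$\cF_\eps(Z\cdot\cU_\eps X)=\cF_\eps Z\cdot X$. These two facts and
Jensen's inequality give the mapping properties. The last rule holds
because the coefficients at $(y+k,\tau_{-k}\omega)$ and at $(y,\omega)$
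agree.

(b) If $y$ is uniformly distributed in $Y$, then the point $\eps(y+k)$ in
the definition of $\cU_\eps$ is uniformly distributed in $x+\eps Y$.

(c) For fixed $y$, the function $\cU_\eps X$ is constant on each cube
$\eps(y+k)-\eps Y$. This gives \eqref{eq:sum}. We differentiate the sum
and use $-\dv\sigma^\eps=f$ to obtain \eqref{eq:divy}.

(d) By density and (a), it suffices to consider
$Z=\varphi(x)F(y,\omega)$ with $\varphi\in C_c(\R^d)$, $F$ bounded and
$\av F=0$. Then $\cF_\eps Z$ is bounded and, by the ergodic theorem,
tends to $0$ weakly in $L^2(Q)$, almost surely. Rellich's theorem and
dominated convergence give the claim.
\end{proof}

We set $W^\eps:=\cU_\eps X^\eps$. By (a), $W^\eps$ inherits the bounds
\eqref{eq:apriori}. It vanishes for $\dist(x,Q)>\sqrt d\,\eps$.

\subsection{Construction of test functions}

We use a boundary layer width $\delta$ and a smoothing length $h$, with
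\begin{equation}\label{eq:scales}
 \sqrt d\,\eps\le h\le\delta^2,\qquad\delta\le\delta_0,
\end{equation}
where $\delta_0=\delta_0(Q)<1$ is small. Let $\rho\in C_c^\infty(\sB_1)$
be the convolution of an even probability density with itself. We set
$SZ:=h^{-d}\rho(\cdot/h)*Z$. Since $A$ does not depend on $x$, the
operator $S$ is self-adjoint for $(\cdot,\cdot)_A$, and $0\le S\le1$.

Near $\partial Q$ we must shift the kernel inwards. There are vectors
$n_0=0,n_1,\dots,n_J$, depending only on $Q$, and smooth functions
$\eta_j\ge0$ with the following properties: $\sum_j\eta_j\le1$ on $\R^d$,
with equality on $Q$; $|\nabla\eta_j|\lesssim\delta^{-1}$ and
$|\nabla^2\eta_j|\lesssim\delta^{-2}$; $\eta_0(x)=1$ if
$\dist(x,\R^d\setminus Q)\ge2\delta$; and
\begin{equation}\label{eq:inward}
 \overline{\sB_{2h}(x+hn_j)}\subset Q\qquad
 \text{for }x\in Q\cap\supp\eta_j .
\end{equation}
Indeed, we take $\eta_0=0$ where $\dist(x,\R^d\setminus Q)\le\delta$. For
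$j\ge1$ we take $\eta_j=(1-\eta_0)\tilde\eta_j$, where $(\tilde\eta_j)$
is a fixed partition of unity near $\partial Q$, subordinate to Lipschitz
charts. The vector $n_j$ is a large multiple of the inward direction of
the chart.

With $\rho_j(x):=h^{-d}\rho(x/h+n_j)$, we associate to $Z\in\cH$ the
test function
\[
 R_\eps Z:=1_Q\sum_{j=0}^J\eta_j\,\cF_\eps(\rho_j*Z).
\]
Its value at $(x,\omega)$ is an average of values $Z(x',x/\eps,\omega)$
with $|x'-x|\lesssim h$. All these values belong to the same material. We
set $N_\delta:=\{x\in\R^d\,|\,\dist(x,\R^d\setminus Q)<3\delta\}$ and,
for time dependent $Z$,
\[
 \cD_\eps(Z):=\Big(\E\int_0^T[\dv R_\eps z+f]^2\,dt\Big)^{1/2}.
\]

\begin{lem}[The unfolded inequality]\label{lem:ineq}
Let $Z$ be admissible, or let $Z=W^{\eps'}$ with
$\eps/2\le\eps'\le\eps$. Set
$c_Z=1+\|Z\|_{L^2(0,T;\cH)}+\int_0^T\Upsilon(Z)$. Then, for all $t\le T$,
\begin{multline*}
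 \int_0^t\Big\{(\partial_tW^\eps,W^\eps-SZ)_A+\Upsilon(W^\eps)
 -\Upsilon(Z)-\ell(W^\eps-Z)\Big\}\\
 \lesssim\frac h\delta\,c_Z+\|1_{N_\delta}Z\|_{L^2(0,T;\cH)}+\cD_\eps(Z).
\end{multline*}
\end{lem}

\begin{proof}
By Jensen's inequality, $\Phi_\eps(R_\eps Z)\le R_\eps(\Phi(Z))$. On
distances of order $h$, the function $\eta_j$ varies by at most
$ch/\delta$. Since $\Phi\ge0$, this implies
\[
 \eta_j\,\cF_\eps\big(\rho_j*\Phi(Z)\big)\le
 \cF_\eps\Big(\rho_j*\big((\eta_j+ch/\delta)\,\Phi(Z)\big)\Big).
\]
We sum over $j$ and integrate:
\begin{equation}\label{eq:jensen}
 \E\int_Q\Phi_\eps(R_\eps Z)\le(1+c'h/\delta)\,\Upsilon(Z).
\end{equation}
Formula \eqref{eq:divR} below shows that $\dv R_\eps z\in L^q(Q)$. Lemma
\ref{lem:defect} and \eqref{eq:apriori} therefore give
\begin{equation}\label{eq:EJ}
 \E\int_0^tJ_\eps(\cdot\,;R_\eps Z)\lesssim\cD_\eps(Z).
\end{equation}

The difference $R_\eps Z-\cF_\eps SZ$ vanishes where
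$\dist(x,\R^d\setminus Q)\ge2\delta$, and elsewhere it depends only on
$1_{N_\delta}Z$. Its norm in $L^2(\R^d\times\Omega)$ is thus
$O(\|1_{N_\delta}Z\|_\cH)$. Up to this error, we may replace $R_\eps Z$
by $\cF_\eps SZ$ in the linear terms of \eqref{eq:EJ}. By Lemma
\ref{lem:unfold} (a),
\begin{gather*}
 \E\int_{\R^d}A_\eps\partial_tX^\eps\cdot(X^\eps-\cF_\eps SZ)
 =(\partial_tW^\eps,W^\eps-SZ)_A,\qquad
 \E\int_Q\Phi_\eps(X^\eps)=\Upsilon(W^\eps),\\
 \E\int_{\R^d}\nabla^s\partial_tU:(\sigma^\eps-\cF_\eps Sz)
 =\int_{\R^d}\av{\cU_\eps(\nabla^s\partial_tU):(\cU_\eps\sigma^\eps-Sz)}.
\end{gather*}
By Lemma \ref{lem:unfold} (b) and the symmetry of $S$, the last
expression differs from $\ell(W^\eps-Z)$ by
$O\big(h\,\|\partial_tU\|_{H^2}(1+\|Z\|_\cH)\big)$. We insert these
relations and \eqref{eq:jensen} in \eqref{eq:EJ}.
\end{proof}

\begin{lem}[The defect in the balance of forces]\label{lem:D}
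{\rm(a)} Let $Z$ be admissible. For fixed $h$ and $\delta$,
\[
 \limsup_{\eps\to0}\cD_\eps(Z)\lesssim
 h^\kappa\delta^{-2}\big(1+\|Z\|_{L^2(0,T;L^q)}\big).
\]
{\rm(b)} Let Assumption \ref{ass:iid} hold and let
$\eps/2\le\eps'\le\eps$. Then
\[
 \cD_\eps(W^{\eps'})\lesssim h^\kappa\delta^{-2}+h^{-d-3}\eps^{\beta\kappa}.
\]
\end{lem}

\begin{proof}
{\em Step 1: The divergence.} In (a) we set $\lambda=0$,
$\bar\sigma=\av z$ and $\tilde\rho_j=\rho_j*\chi_\eps$. In (b) we set
$z=\cU_{\eps'}\sigma^{\eps'}$, $\lambda=\eps'/\eps$,
$\bar\sigma=\E\sigma^{\eps'}$ and
$\tilde\rho_j=\rho_j*\chi_\eps*\chi_{\eps'}$. In both situations
$-\dv\bar\sigma=f$ in $Q$. By \eqref{eq:scales} and \eqref{eq:inward},
\begin{equation}\label{eq:supp}
 x-\supp\tilde\rho_j\subset Q\qquad\text{for }x\in Q\cap\supp\eta_j .
\end{equation}
The field $\cF_\eps(\rho_j*z)$ is obtained by inserting $y=x/\eps$ in
$\chi_\eps*\rho_j*z$, which is smooth in $x$. The $y$-divergence of the
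latter field vanishes in (a). In (b) it is given by \eqref{eq:divy}, with
$\eps'$ in place of $\eps$. The chain rule yields, in $Q$,
\begin{equation}\label{eq:divR}
 \dv R_\eps z=\sum_j\cF_\eps(\rho_j*z)\nabla\eta_j
 +\sum_j\eta_j\,\cF_\eps\Big((1-\lambda)\nabla_x\cdot(\rho_j*z)
 -\lambda\,\rho_j*\cU_{\eps'}f\Big),
\end{equation}
where the last term is absent in (a). We write $\dv R_\eps z+f=g_0+g_1$,
where $g_0-f$ is obtained from \eqref{eq:divR} by replacing $z$ and
$\cU_{\eps'}f$ with their means over $\hat\Omega$.

\smallskip
{\em Step 2: The mean part.} By \eqref{eq:supp}, we have
$\dv(\tilde\rho_j*\bar\sigma)=-\tilde\rho_j*f$ on $Q\cap\supp\eta_j$.
Lemma \ref{lem:unfold} (b) and $\sum_j\eta_j=1$ then give
\[
 g_0=\sum_j(\tilde\rho_j*\bar\sigma-\bar\sigma)\nabla\eta_j
 -\sum_j\eta_j(\tilde\rho_j*f-f).
\]
Each $\tilde\rho_j$ is a probability density supported in
$\{|x|\lesssim h\}$, so that
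$\|\tilde\rho_j*F-F\|_{H^{-1}(\R^d)}\lesssim h\|F\|_{L^2}$. Hence
$\|g_0\|_{H^{-1}}\lesssim h\delta^{-2}(1+\|\bar\sigma\|_{L^q})$ and
$\|g_0\|_{L^q}\lesssim\delta^{-1}(1+\|\bar\sigma\|_{L^q})$. By Lemma
\ref{lem:div} (b),
\[
 [g_0]\lesssim h^\kappa\delta^{-2}(1+\|\bar\sigma\|_{L^q}).
\]

\smallskip
{\em Step 3: The oscillating part.} Each component of $g_1$ is a linear
combination, with bounded coefficients, of a bounded number of terms
\begin{equation}\label{eq:term}
 \eta\;\cF_\eps\big(\psi*(F-\av F)\big).
\end{equation}
Here, for some $j$, the function $\eta$ is $\eta_j$ or one of its first
derivatives, $\psi$ is $\rho_j$ or one of its first derivatives, and $F$
is a component of $z$ or of $\cU_{\eps'}f$. We note that
$\|\eta\|_{C^1}\lesssim h^{-1}$, $\|\psi\|_{L^1}\lesssim h^{-1}$ and
$\|\psi\|_{C^1}\lesssim h^{-d-2}$. In particular,
$\|g_1\|_{L^q(Q\times\Omega)}\lesssim h^{-2}(1+\|z\|_{L^q})$. By Lemma
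\ref{lem:div} (b) and H\"older's inequality, it remains to show
\begin{equation}\label{eq:g1}
 \E\int_0^T\|g_1\|_{H^{-1}(Q)}^2\to0\ \text{ in (a)},\qquad
 \E\int_0^T\|g_1\|_{H^{-1}(Q)}^2\lesssim(h^{-d-3}\eps^\beta)^2\
 \text{ in (b)}.
\end{equation}
The first claim follows from Lemma \ref{lem:unfold} (d) and dominated
convergence in $t$.

In (b), we have $F=\cU_{\eps'}s$, where $s$ is a component of
$\sigma^{\eps'}(t)$ or of $f(t)$. We split
\[
 F-\av F=F_0+\cU_{\eps'}s_1,\qquad
 F_0:=\cU_{\eps'}\E s-\av F,\quad s_1:=s-\E s,
\]
and test \eqref{eq:term} with $\varphi\in C_c^\infty(Q)$,
$\|\varphi\|_{H^1}\le1$. The field $F_0$ does not depend on $\omega$, and
$\av{F_0}=0$. By Lemma \ref{lem:unfold} (a) and (b),
\[
 \Big|\int_Q\eta\varphi\,\cF_\eps(\psi*F_0)\Big|
 =\Big|\int_{\R^d}\big\langle(\cU_\eps(\eta\varphi)-\eta\varphi)\,
 \psi*F_0\big\rangle\Big|\lesssim\eps h^{-2}.
\]
For the other part, let $\psi'=\psi*\chi_\eps*\chi_{\eps'}$ and
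$x_k=\lambda x+\eps'k$. Formula \eqref{eq:sum} gives
\[
 \int_Q\eta\varphi\,\cF_\eps(\psi*\cU_{\eps'}s_1)
 =(\eps')^d\sum_k\int_Q(\eta\varphi)(x)\,\psi'(x-x_k)\,
 s_1(x_k,\tau_{-k}\omega)\,dx .
\]
Only indices with $|k|\le c/\eps$ contribute. In each integral we use
$x_k$ as the variable of integration, recalling
$\frac12\le\lambda\le1$. As a function of $x_k$, the product
$(\eta\varphi)(x)\psi'(x-x_k)$ has compact support in $Q$ by
\eqref{eq:supp}, and its $H^1$-norm is $O(h^{-d-3})$. Uniformly in
$\varphi$, the sum is therefore bounded by a multiple of
\[
 h^{-d-3}\,\eps^d\sum_{|k|\le c/\eps}\|s_1(\cdot,\tau_{-k}\omega)\|_* .
\]
The shifts preserve $\cP$. By \eqref{eq:fluct}, this quantity has
$L^2(\Omega)$-norm $O(h^{-d-3}\eps^\beta)$. This proves \eqref{eq:g1}.
\end{proof}

\subsection{Identification of the limit}

\begin{thm}[Strong two-scale convergence]\label{thm:ident}
Under Assumption \ref{ass:data}, the limit problem has a unique solution
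$Z^0$, and $W^\eps\to Z^0$ in $C([0,T];\cH)$. In case (H), problem
\eqref{eq:effective} has a unique solution $u$, and
$\av{V^0}=(\Sigma(\nabla^su),\Pi(\nabla^su),\nabla^su)$.
\end{thm}

\begin{proof}
{\em Step 1: Uniqueness.} Given two solutions, we test the inequality for
each one with the other one on $(0,t)$ and with itself on $(t,T)$. The
sum of the two inequalities shows that the solutions agree at time $t$.

\smallskip
{\em Step 2: Weak limits are admissible.} Every sequence $\eps\to0$ has a
subsequence with $W^\eps\rightharpoonup Z^0$ in $H^1_*(0,T;\cH)$. The
limit vanishes outside $Q$ and is bounded in
$L^\infty(0,T;L^{\bar q})$. It satisfies $\int_0^T\Upsilon(Z^0)<\infty$,
since $\Upsilon$ is convex and lower semicontinuous. From
$\av{\cU_\eps\sigma^\eps}=\chi_\eps*\E\sigma^\eps$ we obtain
$-\dv\av{z^0}=f$. For $\varphi\in C_c^\infty(Q)$, we use \eqref{eq:divy}
with $\psi=\varphi(-\,\cdot)$ at $x=0$. The right-hand side is $O(\eps)$
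in $L^2(\hat\Omega)$, hence $\int_Q\varphi\,z^0(t)\,dx\in L^2_{sol}$. As
$\varphi$ is arbitrary, $z^0(t,x)\in L^2_{sol}$ for a.e.\ $(t,x)$.

\smallskip
{\em Step 3: The limit inequality.} Let $Z$ be admissible. In Lemma
\ref{lem:ineq} we let first $\eps\to0$, then $h\to0$, and then
$\delta\to0$. With Lemma \ref{lem:D} (a) we find, for every $t$,
\[
 \limsup_{\eps\to0}\Big(\tfrac12\|W^\eps(t)\|_A^2
 +\int_0^t\Upsilon(W^\eps)\Big)
 \le\int_0^t\Big\{(\partial_tZ^0,Z)_A+\Upsilon(Z)+\ell(Z^0-Z)\Big\}.
\]
Weak lower semicontinuity gives \eqref{eq:limit}. The choice $Z=Z^0$
gives $\limsup\|W^\eps(t)\|_A\le\|Z^0(t)\|_A$, hence
$W^\eps(t)\to Z^0(t)$ strongly. The convergence is uniform in $t$ by
equicontinuity, and it holds for the whole family by Step 1.

\smallskip
{\em Step 4: The effective equation in case (H).} Let $\mathcal S_0$ be
the space of all $s\in L^2(Q\times\hat\Omega;\Sy)$ with
$s(x)\in L^2_{sol}$ and $\dv\av s=0$. It is the orthogonal complement of
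\[
 \big\{\nabla^sw+v^s\ \big|\ w\in H^1_0(Q),\
 v\in L^2(Q;\mathcal V^2_{pot})\big\},
\]
and this space is closed by Korn's inequalities on $Q$ and on
$\hat\Omega$. Let $p^0=B^{-1}b^0$. The test functions $Z^0\pm(s,s)$ with
$s\in L^2(0,T;\mathcal S_0)$ show that $Cz^0+p^0=\nabla^su+v^s$, with
$u-U\in H^1_*(0,T;H^1_0(Q))$ and
$v\in H^1_*(0,T;L^2(Q;\mathcal V^2_{pot}))$. The test functions
$(z^0,\tilde b)$ show that $\partial_tp^0\in\partial\Psi(z^0-Bp^0)$.

Thus, for a.e.\ $x$, we have a solution of \eqref{eq:cell} with
$\xi=\nabla^su(\cdot,x)$. The cell problem has a unique solution, bounded
in terms of $\|\xi\|_{H^1}$. This is \cite[Theorem 2.1]{HS}; under our
assumptions it follows from the existence proof of Theorem
\ref{thm:exist}, with $L^2_{sol}$ in place of the solenoidal fields on
$Q$. We conclude that $\av{V^0}$ has the asserted form and that $u$
solves \eqref{eq:effective}. Conversely, the cell solutions that belong
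to any solution of \eqref{eq:effective} satisfy \eqref{eq:limit}, by the
same orthogonality and the subgradient inequality. Hence $u$ is unique.
\end{proof}

\subsection{Comparison of two scales}

\begin{thm}[Two-scale error estimate]\label{thm:cauchy}
Let Assumptions \ref{ass:iid} and \ref{ass:data} hold, and set
$\alpha_0=\theta\beta\kappa^2/(8(d+4))$. Then
\[
 \sup_{t\le T}\|W^\eps(t)-Z^0(t)\|_\cH\lesssim\eps^{\alpha_0}
 \qquad\forall\eps\in(0,1].
\]
\end{thm}

\begin{proof}
By \eqref{eq:apriori}, we may assume that $\eps$ is small. Let
$W=W^\eps$ and $W'=W^{\eps/2}$. We want to test the inequality for each
of these two fields with the other one, using the same $h$ and $\delta$.

Lemmas \ref{lem:ineq} and \ref{lem:D} (b) were stated for
$\lambda=\eps'/\eps\in[\frac12,1]$. Their proofs use only that $\lambda$
and $1/\lambda$ are bounded and that $\sqrt d\max\{\eps,\eps'\}\le h$.
They therefore apply to the pair of scales $(\eps/2,\eps)$ as well as to
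$(\eps,\eps/2)$. The part of $N_\delta$ on which $W$ or $W'$ does not
vanish has measure $O(\delta)$, so that the $L^{\bar q}$-bound gives
$\|1_{N_\delta}W\|_\cH+\|1_{N_\delta}W'\|_\cH\lesssim\delta^\theta$.

We add the two inequalities. The terms with $\Upsilon$ and $\ell$ cancel,
and we obtain
\begin{equation}\label{eq:double}
 \int_0^t\Big\{(\partial_tW,W-SW')_A+(\partial_tW',W'-SW)_A\Big\}
 \lesssim\delta^\theta+h^\kappa\delta^{-2}+h^{-d-3}\eps^{\beta\kappa}.
\end{equation}
Since $S$ is self-adjoint, the integrand is the time derivative of
\begin{multline*}
 \tfrac12\|W\|_A^2+\tfrac12\|W'\|_A^2-(W,SW')_A\\
 =\tfrac14\big(W+W',(1-S)(W+W')\big)_A
 +\tfrac14\big(W-W',(1+S)(W-W')\big)_A .
\end{multline*}
This quantity vanishes at $t=0$, and it is at least
$\frac14\|W-W'\|_A^2$ because $0\le S\le1$. We choose
\[
 h=\eps^{\beta\kappa/(d+4)},\qquad\delta=h^{\kappa/4}.
\]
For small $\eps$, \eqref{eq:scales} is satisfied, and the right-hand side
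of \eqref{eq:double} is at most $3h^{\theta\kappa/4}=3\eps^{2\alpha_0}$.
We have shown that
\[
 \sup_t\|W^\eps(t)-W^{\eps/2}(t)\|_\cH\lesssim\eps^{\alpha_0}.
\]
We apply this estimate to $2^{-n}\eps$ and sum over $n\ge0$. The limit of
$W^{2^{-n}\eps}$ is $Z^0$ by Theorem \ref{thm:ident}.
\end{proof}

\subsection{Conclusion of the proof}

By Lemma \ref{lem:unfold} (a), we have
$V^\eps-\cF_\eps V^0=\cF_\eps M(W^\eps-Z^0)$, and therefore
\begin{equation}\label{eq:R}
 \cR_\eps\lesssim\sup_t\|W^\eps(t)-Z^0(t)\|_\cH .
\end{equation}
By \eqref{eq:sup} and \eqref{eq:apriori},
\begin{equation}\label{eq:E}
 (\E\,\cE_\eps)^4\lesssim
 \int_0^T\E\,\|V^\eps(t)-\av{V^0(t)}\|_*^2\,dt .
\end{equation}

\paragraph{Part (i).}
Theorem \ref{thm:ident} and \eqref{eq:R} give $\cR_\eps\to0$. We write
\[
 V^\eps-\av{V^0}=(V^\eps-\cF_\eps V^0)+\cF_\eps\big(V^0-\av{V^0}\big)
 +\big(\chi_\eps*\av{V^0}-\av{V^0}\big).
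\]
With Lemma \ref{lem:unfold} (d) for the second term, \eqref{eq:E} yields
$\E\,\cE_\eps\to0$. In case (H), Theorem \ref{thm:ident} identifies
$\av{V^0}$. For $w=u^\eps(t)-u(t)\in H^1_0(Q)$, Lemma \ref{lem:div} (a)
gives
\[
 \|w\|_{L^2}^2=-\int_Q\mathcal Tw:\nabla^sw
 \le c(Q)\,\|w\|_{L^2}\|\nabla^sw\|_* .
\]
This is the estimate for the displacements.

\paragraph{Part (ii).}
Theorem \ref{thm:cauchy} and \eqref{eq:R} give
$\cR_\eps\lesssim\eps^{\alpha_0}$. We now write, on $\R^d$,
\[
 V^\eps-\av{V^0}=(V^\eps-\E V^\eps)+(\E V^\eps-\chi_\eps*\E V^\eps)
 +\av{M(W^\eps-Z^0)} .
\]
In $L^2(\Omega;H^{-1}(\R^d))$, the three terms are of the orders
$\eps^\beta$, $\eps$ and $\eps^{\alpha_0}$, by \eqref{eq:fluct},
\eqref{eq:apriori} and Theorem \ref{thm:cauchy}. By \eqref{eq:E}, the
first estimate in \eqref{eq:main} holds with $\alpha=\alpha_0/4$.
Finally, $\cE_\eps$ is a $1$-Lipschitz function of
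$V^\eps\in C([0,T];L^2(Q))$, so that \eqref{eq:conc} provides the second
estimate. This proves Theorem \ref{thm:main}.\qed

\appendix
\section{Examples of random media}\label{sec:examples}

{\em Checkerboards.} Assumption \ref{ass:iid} holds if the unit cells
carry independent, identically distributed materials. The law may be
discrete, as for a two-phase composite. The example in the appendix of
\cite{HS} contains in addition a uniformly distributed shift of the grid.
For each fixed shift, Assumption \ref{ass:iid} holds with $L=\sqrt d$.
Neither the constants nor $\av{V^0}$ depend on the shift, so that
\eqref{eq:main} holds also for the shifted model.

{\em Poisson inclusions.} Let $\omega_i$ be the restriction of a marked
Poisson process to the cell $i+Y$. Assumption \ref{ass:iid} holds if the
material at $y$ is determined, by a translation invariant rule, by the
points within a fixed distance of $y$. Overlapping balls with bounded
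random radii are an example.

{\em Periodic media.} If $\Omega_0$ consists of one point, we obtain
arbitrary measurable periodic coefficients. Then \eqref{eq:main} is a
deterministic estimate.

{\em Ergodic $\R^d$-actions.} Since $L^2(\Omega)$ is separable, an
ergodic $\R^d$-action as in \cite{HS} has at most countably many
eigenvalues. Its restriction to $l\Z^d$ is therefore ergodic for all but
countably many $l>0$. After a change of the unit of length, part (i) of
Theorem \ref{thm:main} applies.

\begin{thebibliography}{99}\small

\bibitem{AN} H.-D. Alber and S. Nesenenko. Justification of
homogenization in viscoplasticity: from convergence on two scales to an
asymptotic solution in $L^2(\Omega)$. {\em J. Multiscale Model.} 1, 2009.

\bibitem{AM} S. Armstrong and J.-C. Mourrat. Lipschitz regularity for
elliptic equations with random coefficients. {\em Arch. Ration. Mech.
Anal.} 219, 2016.

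\bibitem{AS} S. Armstrong and C. Smart. Quantitative stochastic
homogenization of convex integral functionals. {\em Ann. Sci. \'Ec. Norm.
Sup\'er.} 49, 2016.

\bibitem{Br} H. Br\'ezis. {\em Op\'erateurs maximaux monotones et
semi-groupes de contractions dans les espaces de Hilbert.} North-Holland,
1973.

\bibitem{CDG} D. Cioranescu, A. Damlamian, and G. Griso. The periodic
unfolding method in homogenization. {\em SIAM J. Math. Anal.} 40, 2008.

\bibitem{DL} G. Duvaut and J.-L. Lions. {\em Inequalities in Mechanics
and Physics.} Springer, 1976.

\bibitem{FN} J. Fischer and S. Neukamm. Optimal homogenization rates in
stochastic homogenization of nonlinear uniformly elliptic equations and
systems. {\em Arch. Ration. Mech. Anal.} 242, 2021.

\bibitem{FG} G. Francfort and A. Giacomini. On periodic homogenization in
perfect elasto-plasticity. {\em J. Eur. Math. Soc.} 16, 2014.

\bibitem{FG2} G. Francfort and A. Giacomini. Periodic homogenization in
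scalar Hencky plasticity. arXiv:2609.31404, 2026.

\bibitem{Ga} G. P. Galdi. {\em An Introduction to the Mathematical Theory
of the Navier--Stokes Equations.} Second edition, Springer, 2011.

\bibitem{Gi} M. Giaquinta. {\em Multiple Integrals in the Calculus of
Variations and Nonlinear Elliptic Systems.} Princeton University Press,
1983.

\bibitem{GT} D. Gilbarg and N. Trudinger. {\em Elliptic Partial
Differential Equations of Second Order.} Second edition, Springer, 1983.

\bibitem{GO} A. Gloria and F. Otto. An optimal variance estimate in
stochastic homogenization of discrete elliptic equations. {\em Ann.
Probab.} 39, 2011.

\bibitem{HJNSV} S. Haberland, P. Jaap, S. Neukamm, O. Sander, and
M. Varga. Representative volume element approximations in elastoplastic
spring networks. arXiv:2209.12509.

\bibitem{HK} R. Hardt and D. Kinderlehrer. Elastic plastic deformation.
{\em Appl. Math. Optim.} 10, 1983.

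\bibitem{He} M. Heida. Stochastic homogenization of rate-independent
systems and applications. {\em Contin. Mech. Thermodyn.} 29:853--894,
2017.

\bibitem{HN} M. Heida and S. Nesenenko. Stochastic homogenization of
rate-dependent models of monotone type in plasticity. arXiv:1701.03505.

\bibitem{HS} M. Heida and B. Schweizer. Stochastic homogenization of
plasticity equations. {\em ESAIM Control Optim. Calc. Var.} 24:153--176,
2018. Numbering as in arXiv:1604.02291.

\bibitem{JKO} V. V. Jikov, S. M. Kozlov, and O. A. Oleinik. {\em
Homogenization of Differential Operators and Integral Functionals.}
Springer, 1994.

\bibitem{Kr} S. N. Kruzhkov. First order quasilinear equations in several
independent variables. {\em Math. USSR Sb.} 10, 1970.

\bibitem{Ma} K. Marton. A measure concentration inequality for
contracting Markov chains. {\em Geom. Funct. Anal.} 6, 1996.

\bibitem{MT} A. Mielke and A. Timofte. Two-scale homogenization for
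evolutionary variational inequalities via the energetic formulation. {\em
SIAM J. Math. Anal.} 39, 2007.

\bibitem{Mo} J. J. Moreau. Evolution problem associated with a moving
convex set in a Hilbert space. {\em J. Differential Equations} 26, 1977.

\bibitem{NS} A. Naddaf and T. Spencer. Estimates on the variance of some
homogenization problems. Preprint, 1998.

\bibitem{NV} S. Neukamm and M. Varga. Stochastic unfolding and
homogenization of spring network models. arXiv:1707.09500.

\bibitem{Sab} K. Sab. Homogenization of non-linear random media by a
duality method. Application to plasticity. {\em Asymptotic Anal.} 9,
1994.

\bibitem{SV} B. Schweizer and M. Veneroni. Periodic homogenization of the
Prandtl--Reuss model with hardening. {\em J. Multiscale Model.} 2, 2010.

\bibitem{Te} R. Temam. {\em Mathematical Problems in Plasticity.}
Gauthier-Villars, 1985.

\bibitem{Vi} A. Visintin. On homogenization of elasto-plasticity. {\em J.
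Phys. Conf. Ser.} 22, 2005.

\bibitem{Wi} K.-O. Widman. H\"older continuity of solutions of elliptic
systems. {\em Manuscripta Math.} 5, 1971.

\end{thebibliography}
\end{document}
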